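\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\err}{\mathsf e}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\medskip\noindent\textsc{\underline{STEP #1:} #2}}

\title{Stationary determinantal processes: Conditional intensities, entropy bounds and failure of number rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

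\begin{document}
\maketitle

\begin{abstract}
We study number rigidity for the stationary determinantal process on $\R^d$ whose kernel is the projection onto functions with spectrum in a set $E$. Every such process is hyperuniform. It is rigid when $E$ is an interval, but for a ball in dimension $d\ge2$ variance asymptotics do not decide the matter. We prove that the process of the ball (the Fermi-sphere, or multidimensional sine, process) is insertion tolerant, and hence not number rigid, for all $d\ge4$. The same holds for every smooth convex body with three non-zero principal curvatures at each boundary point. In every dimension $d\ge1$, we also construct a compact set $E$ whose process is equivalent to its reduced Palm measure. The main tool bounds the relative entropy of two thinned determinantal processes by the supremum norm of the difference of their kernels. The ball in dimensions two and three remains open.
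\end{abstract}

\tableofcontents

\section{Introduction}

A point process is \emph{number rigid} if the configuration outside any bounded set determines the number of points inside it. This was discovered by Ghosh and Peres \cite{GP} for the Ginibre process and the zeros of the Gaussian entire function, and by Ghosh \cite{Gh} for the sine process. Their proofs exhibit linear statistics of small variance. Rigidity has since been one of the chief reasons to study the variance of hyperuniform processes, and it is among the motivations for the general covariance asymptotics of Krishnapur and Yogeshwaran \cite{KY}. The reach of the variance method is now well understood; see \cite{GL,BDQ,LR24} and the survey \cite{LR25}.

That method gives only a sufficient condition. Slightly perturbed lattices in $d\ge3$ \cite{PS} and intersections of Poisson hyperplanes \cite{KL} are rigid for non-linear reasons, and rigidity is even generic among stationary processes \cite{Bj}. To prove that a hyperuniform process is \emph{not} rigid, one must rule out every measurable estimator of the number of points. This has been done for strongly perturbed lattices \cite{PS}, using independence, and for certain Riesz and Coulomb gases \cite{DV,Th}, using their pair energy.

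We take up this problem for determinantal processes. Ghosh and Krishnapur \cite{GK} proved that such a process can be rigid only if its kernel is a projection. The converse fails in the hyperbolic disc \cite{HS}. On $\R^d$, the translation invariant projections are
\[
K_E(x,y)=\frac1{(2\pi)^d}\int_E e^{i\xi\cdot(x-y)}\,\md\xi ,\qquad 0<|E|<\infty .
\]
The corresponding process $X$ describes free fermions filling the Fermi sea $E$. For a ball it is the Fermi-sphere process of \cite{TSZ}. The Fourier form of the covariance formula (see \cite{KY}) reads
\[
\mathrm{Var}\Big(\sum_{x\in X}\varphi(x)\Big)=\frac1{(2\pi)^d}\int|\hat\varphi(t)|^2S(t)\,\md t,\qquad S(t)=\frac{|E\setminus(E+t)|}{(2\pi)^d}.
\]
Thus $X$ is always hyperuniform, and $S(t)\asymp|t|$ near $0$ when $E$ is a convex body. For $d=1$ this yields rigidity. For $d\ge2$ the function $1/S$ is locally integrable and linear estimators fail. As far as we know, rigidity of the Fermi-sphere process had not been decided in any dimension $d\ge2$, and no set $E$ in any dimension was known to give a non-rigid process. Our results are the following.
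\begin{enumerate}
\item The main result, Theorem \ref{t:main}, is that the Fermi-sphere process is not number rigid for $d\ge4$. More strongly, adding an independent uniform point in a bounded set produces an absolutely continuous law. The theorem covers all smooth convex Fermi seas with enough curvature. It is not perturbative, as these processes have no small parameter.

\item In every dimension, including $d=1$, there is a compact set $E$ for which the process and its reduced Palm measure are equivalent (Theorem \ref{t:all}). So a translation invariant projection kernel does not force rigidity in any dimension, and the rigidity theorems on the line \cite{Gh,BDQ} cannot extend to arbitrary spectra.

\item Both rest on a comparison principle (Proposition \ref{p:compare}). Two thinned determinantal processes have nearly the same conditional intensities if their kernels are close in supremum norm, however far apart the kernels are as operators. Curvature makes this applicable to a sharp Fermi sea and a version of it with half-filled boundary modes.
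\end{enumerate}

Some ingredients are borrowed. Revealing the points one at a time goes back to the sampling algorithm in \cite{HKPV}, and is an instance of a localization scheme \cite{CE}. That conditional kernels form a martingale is central in the work of Bufetov, Qiu and Shamov \cite{BQS}. The formulas for Palm measures and conditional intensities come from \cite{ST,GY}. We believe that the comparison principle and the transfer between scales (Lemma \ref{l:transfer}) are new.

Section \ref{s:cond} develops conditional intensities and the entropy bound. Section \ref{s:tol} states and proves the two theorems. Appendix \ref{a:var} derives a variation formula, and Appendix \ref{a:01} proves a zero-one law for insertion tolerance.

\subsection{Preliminaries on determinantal processes}

We refer to \cite{HKPV,So} for background.

\paragraph{Notation:} We put $\hat g(x)=\int g(\xi)e^{i\xi\cdot x}\md\xi$. A \emph{symbol} is a measurable function $f:\R^d\to[0,1]$ with bounded support. It defines a stationary ergodic determinantal process with kernel $K(x,y)=(2\pi)^{-d}\hat f(x-y)$ and intensity $\lambda=K(0,0)$. Its law is $\PP$, written $\PP_E$ when $f=1_E$. The reduced Palm measure $\PP^x$ is determinantal with kernel $K(y,z)-K(y,x)K(x,z)/\lambda$ \cite{ST}. Relative entropy is denoted by $\KL$, and the trace norm by $\|\cdot\|_1$. For a function $F$ of a configuration, $D_xF(X)=F(X\cup\{x\})-F(X)$.

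The process is \emph{insertion tolerant} when $\PP\ll\PP^x$ for all $x$; see \cite{HS} for equivalent definitions. This excludes rigidity. Indeed, suppose that $\#(X\cap W)=N(X\setminus W)$ holds $\PP$-a.s., where $|W|>0$. Then $\#(X\cap W)=N(X\setminus W)-1$ holds $\PP^x$-a.s.\ for a.e.\ $x\in W$, so $\PP^x\perp\PP$.

\paragraph{Periodic processes:} We mostly work on the torus $\T=\R^d/\ell\mathbb Z^d$ with $\ell$ large. A symbol acts on $L^2(\T)$ as a multiplier on the modes $\xi\in(2\pi/\ell)\mathbb Z^d$. This operator has finite rank and defines a determinantal process on $\T$, with intensity $\lambda_\ell$. It can be sampled by keeping each mode $\xi$ independently with probability $f(\xi)$ and then taking the projection process of the modes kept \cite[Theorem 4.5.3]{HKPV}. If $g$ is Riemann integrable with bounded support and $G$ is the kernel of the multiplier $g$ on $\T$, then
\begin{equation}\label{e:sup}
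\limsup_{\ell\to\infty}\|G\|_\infty\le\|\hat g\|_\infty .
\end{equation}
This follows from Poisson summation for smooth $g$, and by approximating Riemann sums in general. For a random function $F$ on $\T$ and a random operator $Y$ on $L^2(\T)$, we write
\[
\avg F=\frac1{|\T|}\,\E\int_\T F(z)\,\md z,\qquad \tau(Y)=\frac1{|\T|}\,\E\tr Y .
\]

\section{Conditional intensities}\label{s:cond}

Section \ref{s:exact} collects exact formulas for a determinantal process with a few Poisson points added. In Section \ref{s:reveal} we reveal a process gradually and follow the predictions that another process would make about its hidden points. Section \ref{s:entropy} shows when these predictions are accurate.

\medskip
\noindent{\bf Throughout this section we work on $\T$. All symbols are Riemann integrable and supported in one fixed bounded set. Constants $C$ depend only on $d$ and this set.}

\subsection{Exact formulas}\label{s:exact}

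Let $k$ be a symbol with $\sup k<1$, and let $\eps>0$. Let $Q_k$ be the law of the union of the process with symbol $k$ and an independent Poisson process of intensity $\eps$. Let $J$ be the multiplier $k/(1-k)$, and let $J[X]=(J(x,y))_{x,y\in X}$. The determinantal process has Janossy densities $\det J[X]\prod_\xi(1-k(\xi))$. Summing over the choice of Poisson points, the density of $Q_k$ with respect to the unit rate Poisson process is
\[
q_k(X)=e^{(1-\eps)|\T|}\,\det(\eps+J[X])\prod_\xi(1-k(\xi)).
\]
Define the Schur complement $J_X(x,y)=J(x,y)-J(x,X)(\eps+J[X])^{-1}J(X,y)$. As an operator, $0\le J_X\le J$. With
\[
a(x)=\eps+J_X(x,x),\qquad m(x,y)=\sqrt{a(x)a(y)},\qquad \varrho(x,y)=\frac{|J_X(x,y)|}{m(x,y)}<1,
\]
we have
\begin{equation}\label{e:diff}
D_x\log q_k=\log a(x),\qquad D_xD_y\log q_k=\log(1-\varrho(x,y)^2).
\end{equation}

\begin{lemma}\label{l:var}
Let $k_t=k+tg$ be a segment of such symbols, and let $G$ be the kernel of $g$. Write $\E_t$ and $J^t_X$ for the expectation and the Schur complement belonging to $Q_{k_t}$. If $F(X)=O(1+\#X)$, then
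\[
\frac{\md}{\md t}\E_tF=\int G(x,x)\,\E_t[D_xF]\,\md x-\iint G(x,y)\,\E_t\big[J^t_X(y,x)\,D_xD_yF\big]\,\md x\,\md y .
\]
\end{lemma}

The proof is in Appendix \ref{a:var}.

\subsection{Revealing the points}\label{s:reveal}

Let $X$ be the determinantal process with symbol $f^\circ$. Attach independent standard exponential labels to its points. Let $X_s$ be the set of points with label at most $s$, and let $(\cF_s)$ be the filtration generated by $(X_s)$. Each point is still hidden at time $s$ with probability $\delta_s=e^{-s}$. So $X_s$ is determinantal with symbol $(1-\delta_s)f^\circ$.

Let $c^\circ_s(z)$ be $\lambda_\ell$ times the density of the law of $X_s$ under $\PP^z$ with respect to its law under $\PP$. Equivalently, $(1-\delta_s)c_s^\circ$ is the Papangelou intensity of $X_s$, which exists because its symbol is bounded away from $1$. By Campbell's formula, $\avg{c_s^\circ}=\lambda_\ell$, and new points arrive with $\cF_s$-intensity $\delta_sc_s^\circ(z)\,\md z\,\md s$. To disprove rigidity, we have to show that $c^\circ_s$ does not tend to $0$ in probability.

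We shall approximate $c^\circ_s$ by more tractable quantities. A \emph{model} is a pair $(f,\eps)$ of a symbol and a number $\eps\in(0,1)$. Let $\cH$ be the span of the modes on which $f>0$, and let $V=1/f-1$. Define the operator $B_s\ge0$ on $\cH$ by
\[
(\psi,B_s\psi)=(\psi,V\psi)+\frac1\eps\sum_{x\in X_s}|\psi(x)|^2 .
\]
Let $L_s=(\delta_s+B_s)^{-1}$ on $\cH$ and $L_s=0$ on $\cH^\perp$. Put
\[
c_s(z)=\eps+L_s(z,z),\qquad b_s(z)=\delta_sL_s^2(z,z),\qquad \err(\sigma)=\int_0^\sigma\avg{|c_s-c^\circ_s|}\,\md s .
\]
Since $0\le\delta_sL_s\le1$, we have $0\le b_s\le c_s\le C/\delta_s$.

Suppose for a moment that $X$ were the union of the process with symbol $f$ and a Poisson process of intensity $\eps$. Then $X_s$ would have law $Q_k$, with $k=(1-\delta_s)f$ and Poisson intensity $(1-\delta_s)\eps$. In that case $J=(1-\delta_s)/(\delta_s+V)$, and Woodbury's identity gives $J_{X_s}=(1-\delta_s)L_s$. By \eqref{e:diff}, points would arrive with intensity $\delta_sc_s(z)$. So $c_s$ is the model's prediction of $c_s^\circ$, and $\err$ is its accumulated error. Outside Section \ref{s:entropy}, all expectations refer to the true law of $X$.

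\begin{lemma}\label{l:evolve}
For any model and $0\le s\le s'\le\sigma$, the following hold.
\begin{enumerate}
\item $\E\big\|\E[L_{s'}\mid\cF_s]-L_s\big\|_1\le|\T|\,\err(\sigma)$.
\item $\avg{b_{s'}}+\int_s^{s'}\avg{b_t(1-b_t/c_t)}\,\md t\le\avg{b_s}+2\err(\sigma)$.
\item For any random set $A\subseteq\T$ and $0<\beta\le1$, we have
$\avg{1_A(c_s-c_{s'})_+}\le\beta^{-1}\avg{1_Ab_s}+\beta\lambda_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the time index where convenient. Between arrivals, $\md L/\md s=\delta L^2$. An arrival at $z$ changes $L$ by $-w_zw_z^*/c(z)$, where $w_z=L(\cdot,z)$. Note that $\int w_zw_z^*\,\md z=L^2$ and $\delta\|w_z\|^2=b(z)$.

\smallskip
\noindent{\bf (1)} The conditional drift of $L$ is $\delta\int(c-c^\circ)(z)\,w_zw_z^*/c(z)\,\md z$. Since $b\le c$, its trace norm is at most $\int|c-c^\circ|$.

\smallskip
\noindent{\bf (2)} Between arrivals, $\int b=\delta\tr L^2$ has derivative $-\int b+2\delta^2\tr L^3$. An arrival at $z$ changes it by
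\[
\Delta(z)=-\frac{2\delta L^3(z,z)}{c(z)}+\frac{b(z)^2}{\delta c(z)^2},\qquad\text{and}\qquad|\Delta(z)|\le\frac2\delta .
\]
Now $\int\delta c\,\Delta=-2\delta^2\tr L^3+\int b^2/c$, and replacing $c$ by $c^\circ$ in the rate costs at most $2\int|c-c^\circ|$. Adding the two contributions proves the claim.

\smallskip
\noindent{\bf (3)} Let $\widetilde L=(\delta_s/\beta+B_s)^{-1}$. The spectral theorem gives $L_s-\widetilde L\le\beta^{-1}\delta_sL_s^2$. Also
\[
L_{s'}\ge(\delta_s/\beta+B_{s'})^{-1}=\widetilde L-Z,
\]
where $0\le Z\le\beta/\delta_s$ and $Z$ has rank at most $\#(X_{s'}\setminus X_s)$. Hence $c_s-c_{s'}\le b_s/\beta+Z(z,z)$. The expected rank is at most $\delta_s\lambda_\ell|\T|$, so $\tau(Z)\le\beta\lambda_\ell$.
\end{proof}

\subsection{Entropy bounds}\label{s:entropy}

We now show that a model is accurate when $f-f^\circ$ has a small Fourier transform. We allow a small correction $p$, which will be used to cancel a moment of $f-f^\circ$.

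\begin{proposition}[Comparison principle]\label{p:compare}
Let $(f,\eps)$ be a model with $f^\circ\le2f$. Let $\delta=e^{-\sigma}$ satisfy $\eps\le\delta\le1/2$. Let $p$ be a real Riemann integrable function which vanishes outside $\{f=1\}$ and satisfies $|p|\le\delta/4$. Put $g=f-p-f^\circ$ and
\[
h=\frac{\|\hat g\|_\infty\log(1/\eps)+\|p\|_2^2}{\delta^2}+\frac{\eps\log(1/\eps)}{\delta}.
\]
Then $\limsup_{\ell\to\infty}\err(\sigma)\le C(h+\sqrt{\sigma h})$.
\end{proposition}

\begin{proof}
All the laws $Q$ in this proof have Poisson intensity $\eps'=(1-\delta)\eps\ge\eps/2$. Put
\[
k=(1-\delta)f,\qquad k_t=(1-\delta)(f^\circ+tg),\quad 0\le t\le1 .
\]
We mark the objects of Section \ref{s:exact} with $t$ when they belong to $k_t$, and leave them unmarked when they belong to $k$.

\step{1}{Entropy along the segment.}
The hypotheses give $0\le k_t\le2k$, $\ 1-k_t\ge\delta/2$ and $1-k_t\ge t(1-k)/2$. Therefore $J,J^t\le2/\delta$ and $J^t\le(4/t)J$. Schur complements are monotone in the matrix, so
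\begin{equation}\label{e:dom}
m_t\le(4/t)\,m .
\end{equation}
Next, $\eps'\le a\le C/\delta$. Also $a(y)(1-\varrho(x,y)^2)\ge\eps'$, since the left side is the value of $a(y)$ for the configuration $X\cup\{x\}$. Hence
\[
|\log a|\le C\log(1/\eps),\qquad|\log(1-\varrho^2)|\le C\varrho^2\log(1/\eps).
\]
From $J_X^2\le(2/\delta)J_X$ we get $\int|J_X(x,y)|^2\md y\le2a(x)/\delta$. Since $2/m\le1/a(x)+1/a(y)$,
\begin{equation}\label{e:ward}
\iint m\varrho^2\,\md x\,\md y=\iint\frac{|J_X(x,y)|^2}{m(x,y)}\,\md x\,\md y\le\frac{2|\T|}\delta .
\end{equation}
These bounds hold equally for $k_t$. Using \eqref{e:dom}, \eqref{e:ward} and the Cauchy--Schwarz inequality,
\begin{equation}\label{e:cubic}
\iint|J^t_X|\,(\varrho_t^2+\varrho^2)\le\iint m_t\varrho_t^2+\frac2{\sqrt t}\iint(m_t\varrho_t^2)^{1/2}(m\varrho^2)^{1/2}\le\frac{C|\T|}{\delta\sqrt t}.
\end{equation}

Since $\E_t[\partial_t\log q_{k_t}]=0$, the derivative of $\KL(Q_{k_t}\|Q_k)$ is given by Lemma \ref{l:var} applied to the fixed function $F=\log(q_{k_t}/q_k)$. Insert \eqref{e:diff} and \eqref{e:cubic}, and integrate over $t$. With $G$ the kernel of $g$, we obtain
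\begin{equation}\label{e:segment}
\KL(Q_{k_0}\|Q_k)\le\KL(Q_{k_1}\|Q_k)+C|\T|\,\|G\|_\infty\,\frac{\log(1/\eps)}\delta .
\end{equation}

\step{2}{The two ends of the segment.}
The laws $Q_{k_1}$ and $Q_k$ arise by the same procedure from independent Bernoulli variables attached to the modes. The parameters differ only where $p\ne0$, and there $k=1-\delta$. By data processing,
\[
\KL(Q_{k_1}\|Q_k)\le\sum_\xi\frac{(k_1-k)^2}{k(1-k)}\le\frac1\delta\sum_\xi p(\xi)^2,
\]
where the first sum is over modes with $p\neq0$.

Let $P$ be the true law of $X_\sigma$. Adding Poisson points to $P$ gives $Q_{k_0}$, so $P$ has density at most $e^{\eps|\T|}q_{k_0}$. Each added point changes $\log(q_{k_0}/q_k)$ by at most $C\log(1/\eps)$. Hence
\[
\KL(P\|Q_k)\le\eps|\T|+\E_P\log(q_{k_0}/q_k)\le C|\T|\,\eps\log(1/\eps)+\KL(Q_{k_0}\|Q_k).
\]
Together with \eqref{e:sup} and \eqref{e:segment}, this gives $\limsup_\ell|\T|^{-1}\KL(P\|Q_k)\le C\delta h$.

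\step{3}{From entropy to intensities.}
Given $X_\sigma$, its labels have the same law under the true process and under the model. So $\KL(P\|Q_k)$ is also the relative entropy of the two laws of the path $(X_s)_{s\le\sigma}$. The likelihood formula for marked point processes \cite[Chapter 14]{DVJ} gives
\[
\frac{\KL(P\|Q_k)}{|\T|}=\int_0^\sigma\delta_s\Big\langle c_s^\circ\log\frac{c_s^\circ}{c_s}-c_s^\circ+c_s\Big\rangle\md s\ge\delta\int_0^\sigma\big\langle(\sqrt{c_s}-\sqrt{c_s^\circ})^2\big\rangle\,\md s .
\]
Finally, $|c-c^\circ|\le(\sqrt c-\sqrt{c^\circ})^2+2\sqrt{c^\circ}\,|\sqrt c-\sqrt{c^\circ}|$ and $\avg{c^\circ}\le C$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Insertion tolerance of Fermi seas}\label{s:tol}

We state the two theorems in Section \ref{s:thms} and discuss their scope in Section \ref{s:ex}. Section \ref{s:shell} constructs a sequence of models for a curved Fermi sea and proves the key lemma relating consecutive ones. The proofs of the theorems are completed in Section \ref{s:proofs}.

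\subsection{The theorems}\label{s:thms}

\begin{theorem}[Curved Fermi seas]\label{t:main}
Let $E\subset\R^d$ be a convex body with $C^\infty$ boundary. Assume that at every boundary point at least three principal curvatures are non-zero. Then $\PP_E\ll\PP_E^x$ for all $x\in\R^d$. Thus the process is insertion tolerant. For no bounded set $W$ of positive measure is the number of points in $W$ determined by the configuration outside $W$. In particular, this holds for the Fermi-sphere process in every dimension $d\ge4$.
\end{theorem}

\begin{theorem}[All dimensions]\label{t:all}
For every $d\ge1$ there is a compact set $E\subset\R^d$ of positive measure such that $\PP_E$ and $\PP_E^x$ are mutually absolutely continuous for all $x$.
\end{theorem}

\begin{remark}
In Theorem \ref{t:main} we do not claim the reverse relation $\PP_E^x\ll\PP_E$.
\end{remark}

\subsection{Examples and limitations}\label{s:ex}

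The proof of Theorem \ref{t:main} half-fills the modes within distance about $T$ of $\partial E$. It uses Proposition \ref{p:compare} with $\delta$ slightly smaller than $T$, and so it needs $\|\hat g\|_\infty\le T^{2+\kappa}$ for some $\kappa>0$.
\begin{enumerate}
\item \emph{The sine process.} Here $\|\hat g\|_\infty$ is of order $T$ and the method fails. It must fail, since the process is rigid \cite{Gh}.
\item \emph{The Fermi-sphere process.} At distance $1/T$ the transform $\hat g$ is of order $T^{(d+1)/2}$. This suffices exactly when $d\ge4$. Dimension three is the borderline case of our estimate.
\item \emph{Products of sine kernels.} For a cube, the flat faces again give order $T$, and we obtain nothing.
\end{enumerate}

\noindent{\bf Question}: Is the Fermi-sphere process insertion tolerant for $d=2,3$? We expect that it is.

\subsection{Half-filled shells and transfer between scales}\label{s:shell}

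Here $E$ is as in Theorem \ref{t:main}, $f^\circ=1_E$, and constants may depend on $E$. Translating $E$ does not change the process, so we assume that $0$ is interior to $E$. Write $\xi=(1+u)^{1/d}\theta$ with $\theta\in\partial E$, so that $E=\{u\le0\}$. Then $\md\xi=|E|\,\md u\,\omega(\md\theta)$, where $\omega$ is a probability measure on $\partial E$ with smooth density. By the curvature assumption, $\hat\omega$ and each of its derivatives are $O((1+|y|)^{-3/2})$ \cite[Chapter VIII, \S3.2]{St}.

Call a symbol $f$ a \emph{$T$-profile} if it is a step function of $u$, equals $1_E$ for $|u|>T$, is at least $1/2$ on $E$, and has integral $|E|$.

\begin{lemma}\label{l:shell}
Let $T$ be small enough, depending on $E$. Let $f$ be a $T$-profile and $T^6\le\eps\le T^3$. If $T^{16/15}\le e^{-\sigma}\le1/2$, then the model $(f,\eps)$ satisfies
\[
\limsup_{\ell\to\infty}\err(\sigma)\le C\,T^{16/15}e^{\sigma}.
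\]
\end{lemma}

\begin{proof}
Put $U=T^{1/3}$ and $p=p_0(1_{\{-2U<u\le-U\}}-1_{\{-3U<u\le-2U\}})$. Choose $p_0$ so that $g=f-p-1_E$ satisfies $\int ug\,\md u=0$. Then $|p_0|\le T^2/U^2=T^{4/3}\le e^{-\sigma}/4$ and $\|p\|_2^2\le CT^3$. Moreover,
\[
\int g\,\md u=0,\qquad\int|ug|\,\md u\le CT^2,\qquad\int u^2|g|\,\md u\le CT^2U .
\]
We have $\hat g(y)=|E|\int g(u)\,\hat\omega((1+u)^{1/d}y)\,\md u$. The first and second $u$-derivatives of $\hat\omega((1+u)^{1/d}y)$ are $O((1+|y|)^{-1/2})$ and $O((1+|y|)^{1/2})$ respectively. Taylor expansion at $u=0$ therefore gives
\[
|\hat g(y)|\le C\min\big\{T^2(1+|y|)^{-1/2},\ T^2U(1+|y|)^{1/2}\big\}\le CT^2U^{1/2}=CT^{13/6}.
\]
So Proposition \ref{p:compare} applies with $h\le CT^{13/6}e^{2\sigma}\log(1/T)$. The claim follows, since $\sigma\le C\log(1/T)$ and $13/12>16/15$.
\end{proof}

Before going on, we describe the idea. For a model, $L-\delta L^2=LBL$. So $c$ splits into $b$, which measures correlation with the hidden points, and $c-b$, which measures correlation with the half-filled modes and the Poisson points. Where $b$ is small compared with $c$, Lemma \ref{l:evolve}(3) says that $c$ hardly decreases any more. A given model eventually becomes inaccurate and must be replaced by one with a thinner shell. The main task is to show that this replacement does not make $b$ grow.

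\paragraph{The models:} Fix a large $\sigma_0\ge10^4$ and then a small $T_*$, both to be specified. Constants $C$ will not depend on them. For $j\ge0$, set
\begin{gather*}
\sigma_j=(1.01)^j\sigma_0,\qquad t_j=\sigma_{j+1}-\sigma_j,\qquad T_j=T_*e^{-0.97\sigma_j},\qquad\eps_j=T_j^3,\\
\gamma_j=e^{-0.98t_j},\qquad\eta_j=e^{-0.01t_j},\qquad r_j=T_*^{16/15}e^{-0.01\sigma_j}.
\end{gather*}
Then $\gamma_jT_j/T_{j+1}=\eta_j$, $\ T_j^6\le\eps_{j+1}\le T_j^3$, and $\eps_j\le T_j^{16/15}e^{\sigma_{j+2}}\le r_{j+1}$.

\emph{Model $j$} has $\eps=\eps_j$. Its symbol is $1$ on $\{u<-T_j\}$, $\ 1/2$ on $\{|u|\le T_j\}$ and $0$ elsewhere. We write $\cH_j,V_j,B^j,L^j,c^j,b^j$ for its objects. Thus $V_j$ is the indicator of $\{|u|\le T_j\}$ on $\cH_j$.

\emph{Model $j^\natural$} has $\eps=\eps_{j+1}$ and space $\cH_{j+1}$. Its function $V$ is $0$ on $\{u<-T_j\}$, $\ \gamma_j$ on $\{-T_j\le u<-T_{j+1}\}$, and a constant $v_j$ on $\{|u|\le T_{j+1}\}$. We choose $v_j$ so that the symbol has integral $|E|$, that is,
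\[
\frac2{1+v_j}=1+\frac{\gamma_j}{1+\gamma_j}\cdot\frac{T_j-T_{j+1}}{T_{j+1}} .
\]
This gives $1-2\eta_j\le v_j\le1$.

Both symbols are $T_j$-profiles. Fix an integer $n$ and take $\ell$ large, depending on $n,\sigma_0,T_*$. By Lemma \ref{l:shell}, models $j$ and $j^\natural$ satisfy
\begin{equation}\label{e:errj}
\err(\sigma_{j+2})\le Cr_{j+1}\qquad\text{for all }j\le n .
\end{equation}

The interval $[\sigma_j,\sigma_j+0.01t_j]$ has length at least $1$. By \eqref{e:errj}, Lemma \ref{l:evolve}(2) and Markov's inequality, it contains a deterministic time $s_j$ such that
\begin{gather}
\avg{|c_{s_j}-c^\circ_{s_j}|}\le Cr_j\quad\text{for the models $j$, $j-1$ and $(j-1)^\natural$},\label{e:good}\\
\avg{b_j(1-b_j/c_j)}\le C/t_j .\label{e:flux}
\end{gather}
Here $b_j=b^j_{s_j}$ and $c_j=c^j_{s_j}$, and for $j=0$ only model $0$ is meant. Put
\[
\Phi_j=\tau(L^j_{s_j})-\avg{b_j}\ge0 .
\]

\begin{lemma}[Transfer between scales]\label{l:transfer}
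If $\sigma_0$ is large enough, then for $j<n$:
\begin{enumerate}
\item $\Phi_{j+1}\ge(1-C\eta_j)\Phi_j-Cr_j$;
\item $\avg{1_Ab_{j+1}}\le2\avg{1_Ab_j}+C(\eta_j+r_j)$ for every $\cF_{s_j}$-measurable random set $A\subseteq\T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $s=s_j$, $s'=s_{j+1}$, $\delta=\delta_s$, $\delta'=\delta_{s'}$, and drop the index $j$ from $\gamma,\eta,r$. Since $s'-s\ge0.99t_j$, we have $\delta'/(\gamma\delta)\le\eta$. Let
\[
\mu=\delta L^j_s,\qquad L'=L^{j+1}_{s'},
\]
and let $L^\natural,B^\natural$ belong to model $j^\natural$ at time $s'$. On $\cH_{j+1}$ define
\[
B^\sharp=B^{j+1}_{s'}+\gamma V_j,\qquad L^\sharp=(\delta'+B^\sharp)^{-1},\qquad N=\delta'(L^\sharp)^2 .
\]
Then $N\le L^\sharp\le L'$. Put $\Phi^\sharp=\tau(L^\sharp B^\sharp L^\sharp)=\tau(L^\sharp)-\tau(N)$. By \eqref{e:good}, each of $\tau(L^j_s)$, $\tau(L')$ and $\tau(L^\natural)$ is within $Cr$ of $\lambda_\ell$. In particular $\Phi^\sharp\le C$.

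\step{1}{The term $\gamma V_j$ has little effect.}
Since $v_j\ge1-2\eta$ and $\gamma\le\eta$, we have $B^\natural\ge(1-3\eta)B^\sharp$. For $\eta\le1/6$, the spectral theorem gives
\[
L^\natural\le\big(\delta'+(1-3\eta)B^\sharp\big)^{-1}\le L^\sharp+6\eta\,L^\sharp B^\sharp L^\sharp .
\]
Taking traces,
\begin{equation}\label{e:sharp}
\tau(L^\sharp)\ge\lambda_\ell-6\eta\Phi^\sharp-Cr,\qquad\Delta:=\tau(L'-L^\sharp)\le6\eta\Phi^\sharp+Cr .
\end{equation}
Since $\delta'L'$ and $\delta'L^\sharp$ are contractions and $L'\ge L^\sharp$, we also have
\begin{equation}\label{e:bN}
|\T|^{-1}\,\E\|\delta'L'^2-N\|_1\le2\Delta .
\end{equation}

\step{2}{The operator $N$ lives where $\mu$ is close to $1$.}
On $\cH_j$ we have $1-\mu\le B^j_s/\delta$. For $\psi\in\cH_{j+1}\subseteq\cH_j$ we have $\gamma(\psi,B^j_s\psi)\le(\psi,B^\sharp\psi)$, because $X_s\subseteq X_{s'}$ and $\eps_{j+1}\le\eps_j$. Therefore
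\begin{equation}\label{e:off}
\tau\big((1-\mu)N\big)\le\frac{\delta'}{\gamma\delta}\,\tau(L^\sharp B^\sharp L^\sharp)\le\eta\Phi^\sharp .
\end{equation}

\step{3}{The martingale property.}
The operator $\mu1_A\mu$ is an $\cF_s$-measurable positive contraction. Use $N\le L'$, then Lemma \ref{l:evolve}(1) for model $j+1$, and then $L^{j+1}_s\le1/\delta$. This gives
\begin{equation}\label{e:on}
\tau(1_A\mu N\mu)\le\tau(1_A\mu L^{j+1}_s\mu)+Cr\le\delta^{-1}\tau(1_A\mu^2)+Cr=\avg{1_Ab_j}+Cr .
\end{equation}

\step{4}{Conclusion.}
We have $N\le2\mu N\mu+2(1-\mu)N(1-\mu)$ and $(1-\mu)^2\le1-\mu$. So \eqref{e:sharp}--\eqref{e:on} prove the second statement.

For the first, take $A=\T$ and use $1-\mu^2\le2(1-\mu)$. Then \eqref{e:off} and \eqref{e:on} give
\[
\tau(N)\le\tau(\mu N\mu)+2\tau\big((1-\mu)N\big)\le\avg{b_j}+2\eta\Phi^\sharp+Cr .
\]
Subtracting this from the first inequality in \eqref{e:sharp} yields $(1+8\eta)\Phi^\sharp\ge\Phi_j-Cr$. Finally, by \eqref{e:bN} and \eqref{e:sharp},
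\[
\Phi_{j+1}\ge\big(\tau(L^\sharp)+\Delta\big)-\big(\tau(N)+2\Delta\big)=\Phi^\sharp-\Delta\ge(1-6\eta)\Phi^\sharp-Cr .\qedhere
\]
\end{proof}

\subsection{Proofs of the theorems}\label{s:proofs}

Both proofs produce a lower bound on $\avg{\min(c^\circ_s,M)}$ that is uniform in $s$ and $\ell$. The next lemma carries such a bound over to $\R^d$.

\begin{lemma}\label{l:limit}
Consider determinantal processes as in Section \ref{s:reveal} on tori of sides $\ell_n\to\infty$, whose kernels converge locally uniformly to $K_E$. Suppose that $s_n\to\infty$ and
\[
\liminf_{n\to\infty}\avg{\min(c^\circ_{s_n},M)}\ge a .
\]
Then every event $\mathcal A$ satisfies $\lambda\,\PP_E^0(\mathcal A)+M\,\PP_E(\mathcal A^c)\ge a$. In particular, $\PP_E^0$ and $\PP_E$ are not mutually singular if $a>0$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a continuous local function of the configuration with values in $[0,1]$. On the $n$th torus, translation invariance and the definition of $c^\circ$ give
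\[
\lambda_{\ell_n}\E^0[\varphi(X_{s_n})]+M\,\E[1-\varphi(X_{s_n})]=\big\langle c^\circ_{s_n}\varphi_z+M(1-\varphi_z)\big\rangle\ge\avg{\min(c^\circ_{s_n},M)},
\]
where $\varphi_z=\varphi(X_{s_n}-z)$. The kernels of the thinned processes and of their Palm measures converge locally uniformly. So their laws converge weakly to $\PP_E$ and $\PP_E^0$. Let $n\to\infty$, and then approximate $1_{\mathcal A}$ by such $\varphi$ in $L^1(\PP_E+\PP_E^0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We use the models and times of Section \ref{s:shell}.

\step{1}{A uniform lower bound on $\Phi_j$.}
At time $0$, the operator $L^0$ is the multiplier given by the symbol of model $0$, call it $f$. Hence
\[
\tau(L^0_0)-\avg{b^0_0}=\frac1{|\T|}\sum_\xi f(\xi)(1-f(\xi))\longrightarrow\frac{\lambda T_0}2\qquad(\ell\to\infty).
\]
By parts (1) and (2) of Lemma \ref{l:evolve} and by \eqref{e:errj}, $\Phi_0\ge\lambda T_0/3-Cr_0$ for large $\ell$.

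Fix $\sigma_0$ so large that Lemma \ref{l:transfer} applies and $C\sum_j\eta_j\le1/2$. With $\sigma_0$ fixed, $T_0$ is a constant multiple of $T_*$, whereas $\sum_jr_j$ is a constant multiple of $T_*^{16/15}$. So we can fix $T_*$ small enough that Lemma \ref{l:transfer}(1) gives
\begin{equation}\label{e:Phi}
\Phi_j\ge\Phi_*:=\lambda T_0/12\qquad\text{for all }j\le n .
\end{equation}
The number $\Phi_*>0$ does not depend on $n$ or $\ell$.

\step{2}{The intensity does not escape to infinity.}
Let $A_j=\{z:b_j(z)\le c_j(z)/2\}$. On $A_j$ we have $b_j\le2b_j(1-b_j/c_j)$, and off $A_j$ we have $c_j-b_j\le2b_j(1-b_j/c_j)$. So \eqref{e:flux} and \eqref{e:Phi} give
\begin{equation}\label{e:A}
\avg{1_{A_j}b_j}\le C/t_j,\qquad\avg{1_{A_j}c_j}\ge\Phi_*-C/t_j .
\end{equation}
For $M>0$, put $\Psi_j=\avg{1_{A_j}\min(c_j,M)}$. Since $c_{j+1}<2b_{j+1}$ off $A_{j+1}$,
\[
\Psi_{j+1}\ge\avg{1_{A_j}\min(c_{j+1},M)}-2\avg{1_{A_j}b_{j+1}} .
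\]
By Lemma \ref{l:transfer}(2) and \eqref{e:A}, the last average is at most $C(t_j^{-1}+\eta_j+r_j)$.

In the first average, \eqref{e:good} lets us replace $c_{j+1}$ by $c^j_{s_{j+1}}$ at cost $Cr_j$. Lemma \ref{l:evolve}(3) for model $j$, with $\beta=t_j^{-1/2}$, then lets us replace $c^j_{s_{j+1}}$ by $c_j$ at cost $Ct_j^{-1/2}$. Hence, whatever the value of $M$,
\[
\Psi_{j+1}\ge\Psi_j-C\big(t_j^{-1/2}+\eta_j+r_j\big).
\]
These errors are summable, because $t_j$ grows geometrically.

Choose $i$, independently of $n$ and $\ell$, so large that $C/t_i$ and the sum of the errors over $j\ge i$ are each at most $\Phi_*/4$. Take $M=Ce^{\sigma_{i+1}}$, an upper bound for $c_i$. Then $\Psi_i=\avg{1_{A_i}c_i}$, and \eqref{e:A} gives $\Psi_n\ge\Phi_*/2$ for $n\ge i$. By \eqref{e:good},
\[
\avg{\min(c^\circ_{s_n},M)}\ge\Phi_*/2-Cr_n .
\]

\step{3}{Passage to $\R^d$.}
Let $n\to\infty$, with $\ell=\ell_n$ large enough for each $n$. By Lemma \ref{l:limit}, $\PP_E^0$ and $\PP_E$ are not mutually singular. Lemma \ref{l:01} upgrades this to $\PP_E\ll\PP_E^x$ for all $x$.
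\end{proof}

The second theorem is easier, because the spectrum can be designed so that $b$ is small everywhere.

\begin{proof}[Proof of Theorem \ref{t:all}]
\step{1}{Construction of $E$.}
Let $\alpha_j=4^{-j-1}$ and $E_0=[0,1]^d$. We build decreasing finite unions $E_j$ of closed dyadic cubes, and put $f_j=(1-\alpha_j)1_{E_j}$.

Divide $E_j$ into dyadic cubes of side $1/N$. To form $E_{j+1}$, keep each cube independently with probability $(1-\alpha_j)/(1-\alpha_{j+1})$. The values of $f_{j+1}-f_j$ on these cubes are independent, bounded and centred. So $|\hat f_{j+1}-\hat f_j|$ is at most $N^{-d}$ times the modulus of a random trigonometric polynomial of degree at most $N$ with at most $N^d$ terms. By the Salem--Zygmund inequality \cite[Chapter 6]{Ka}, some outcome has
\[
\|\hat f_{j+1}-\hat f_j\|_\infty\le CN^{-d/2}\sqrt{\log N}.
\]
Thus, for any prescribed numbers $\zeta_j\in(0,1/4]$, we can arrange that $\|\hat f_n-\hat f_j\|_\infty\le\zeta_j$ whenever $n\ge j$. The set $E=\bigcap_jE_j$ is compact, $f_j\to1_E$ in $L^1$, and $|E|\ge1/2$.

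\step{2}{Control of the intensity.}
Put $\sigma_j=3\log(1/\alpha_j)$. Fix $n$ and take $f^\circ=f_n$. For $j\le n$ we have $f^\circ\le2f_j$, so Proposition \ref{p:compare} applies to the model $(f_j,\eps_j)$ with $p=0$. Choose first $\eps_j\le\alpha_j$ and then $\zeta_j$ so small, independently of $n$, that this model has $\err(\sigma_{j+1}+1)\le\alpha_j$ for large $\ell$.

Pick $s_j\in[\sigma_j,\sigma_j+1]$ at which models $j-1$ and $j$ satisfy $\avg{|c-c^\circ|}\le C\alpha_j$. Let $b_j,c_j$ belong to model $j$ at time $s_j$. In that model $V\ge\alpha_j$, so $L\le1/\alpha_j$ and $b_j\le\alpha_j^2c_j$. Lemma \ref{l:evolve}(3), with $A=\T$ and $\beta=\alpha_j$, gives
\[
\avg{\min(c_{j+1},M)}\ge\avg{\min(c_j,M)}-C\alpha_j .
\]
Fix $i$, and let $M=Ce^{\sigma_i}$ be an upper bound for $c_i$. Summing over $i\le j<n$, we get $\avg{\min(c^\circ_{s_n},M)}\ge\lambda_\ell-C\alpha_i$.

Now Lemma \ref{l:limit} applies with $a=\lambda-C\alpha_i$. So every event $\mathcal A$ with $\PP_E(\mathcal A)=1$ has $\PP_E^0(\mathcal A)\ge1-C\alpha_i/\lambda$. Letting $i\to\infty$ shows that $\PP_E^0\ll\PP_E$. Stationarity and Lemma \ref{l:01} complete the proof.
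\end{proof}

\appendix

\section{Appendix: Proof of the variation formula}\label{a:var}

Both sides of the identity in Lemma \ref{l:var} are integrals of $F$ against finite signed measures on configurations, under which $\#X$ has all moments. Such measures are determined by their generating functionals. So it is enough to take $F(X)=\prod_{x\in X}(1+v(x))$, with $v$ measurable and $-1\le v\le0$.

Let $K$ be the multiplier $k_t$, and write $J$ for $J^t$. Then $\E_tF=e^{\eps\int v}\det(1+Kv)$, so
\begin{equation}\label{e:gen}
\frac{\md}{\md t}\E_tF=\E_tF\cdot\Big(\tr(Gv)-\tr\big(vGv\,(1+Kv)^{-1}K\big)\Big).
\end{equation}
The product $\det(\eps+J[X])\,J_X(y,x)$ is a bordered determinant. Expanding in $\eps$, it equals
\[
\sum_{Y\subseteq X}\eps^{\#(X\setminus Y)}\det\begin{pmatrix}J(y,x)&J(y,Y)\\ J(Y,x)&J[Y]\end{pmatrix}.
\]
Fredholm's series for the first minor therefore gives
\begin{equation}\label{e:minor}
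\E_t[F\,J_X]=\E_tF\cdot\big(1+J(1+v)\big)^{-1}J=\E_tF\cdot(1+Kv)^{-1}K .
\end{equation}
Since $D_xF=v(x)F$ and $D_xD_yF=v(x)v(y)F$, the right side of the identity in Lemma \ref{l:var} equals \eqref{e:gen}. \qed

\section{Appendix: A zero-one law for insertion tolerance}\label{a:01}

\begin{lemma}\label{l:01}
Let $E\subset\R^d$ be compact with $|E|>0$. If $\PP_E^0$ and $\PP_E$ are not mutually singular, then $\PP_E\ll\PP_E^x$ for all $x$.
\end{lemma}

\begin{proof}
Let $K=K_E$ and let $\cH$ be its range, a space of entire functions. For $z\in\mathbb C^d$, let $e_z\in\cH$ represent evaluation at $z$. Let $W_n$ be the centred ball of radius $n$. The operator $K_n=1_{W_n}K1_{W_n}$ is compact, and its norm is less than $1$ because no non-zero element of $\cH$ has compact support. Put
\[
J=K+K1_{W_n}(1-K_n)^{-1}1_{W_n}K .
\]
This is a bounded positive operator on $\cH$, and on $W_n\times W_n$ its kernel is that of $K_n(1-K_n)^{-1}$. Let $J^{(n)}$ be its Schur complement at $X\cap W_n$, with $\eps=0$. Then $0\le J^{(n)}\le J$.

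For $x\in W_n$, the Janossy densities show that $J^{(n)}(x,x)$ is the density of $\lambda\PP_E^x$ with respect to $\PP_E$ on the $\sigma$-field of $X\cap W_n$. The computation \eqref{e:minor}, with $v=0$ and $\eps=0$, gives $\E J^{(n)}=K$ on $W_n\times W_n$. By analytic continuation this holds as an identity of operators on $\cH$.

So $x\mapsto J^{(n)}(x,x)$ extends to an entire function $c_n(z)$, which pairs $J^{(n)}e_{\bar z}$ with $e_z$. By the Cauchy--Schwarz inequality, $\E|c_n(z)|\le\|e_z\|\,\|e_{\bar z}\|$. The sequence $c_n(z)$ is a martingale for $z\in W_1$, and hence for all $z\in\mathbb C^d$ by analytic continuation. By Doob's inequality, the integrals of $|c_n|$ over any fixed compact subset of $\mathbb C^d$ are a.s.\ bounded in $n$. By Montel's theorem and martingale convergence, $c_n$ a.s.\ converges locally uniformly to an entire function $c_\infty$.

For real $x$, the variable $c_\infty(x)$ is the density of the absolutely continuous part of $\lambda\PP_E^x$. Hence the event that $c_\infty$ vanishes identically on $\R^d$ is translation invariant up to null sets. By hypothesis its probability is less than $1$, so by ergodicity \cite{So} it is $0$. The real zeros of $c_\infty$ then a.s.\ form a Lebesgue null set. By Fubini's theorem and stationarity, $c_\infty(x)>0$ a.s.\ for every $x$. This is the assertion.
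\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Bj} M.~Bj\"orklund. Generic point processes are intermittently hyperuniform and maximally rigid. arXiv:2611.01975.
\bibitem{BDQ} A.~I. Bufetov, Y.~Dabrowski and Y.~Qiu. Linear rigidity of stationary stochastic processes. \emph{Ergodic Theory Dynam. Systems} 38 (2018).
\bibitem{BQS} A.~I. Bufetov, Y.~Qiu and A.~Shamov. Kernels of conditional determinantal measures and the Lyons--Peres completeness conjecture. \emph{J. Eur. Math. Soc.} 23 (2021).
\bibitem{CE} Y.~Chen and R.~Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. \emph{Proc. FOCS} (2022).
\bibitem{DVJ} D.~J. Daley and D.~Vere-Jones. \emph{An Introduction to the Theory of Point Processes}, Vol.~II. Springer, 2008.
\bibitem{DV} D.~Dereudre and T.~Vasseur. Number-rigidity and $\beta$-circular Riesz gas. \emph{Ann. Probab.} 51 (2023).
\bibitem{GY} H.-O. Georgii and H.~J. Yoo. Conditional intensity and Gibbsianness of determinantal point processes. \emph{J. Stat. Phys.} 118 (2005).
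\bibitem{Gh} S.~Ghosh. Determinantal processes and completeness of random exponentials: the critical case. \emph{Probab. Theory Related Fields} 163 (2015).
\bibitem{GK} S.~Ghosh and M.~Krishnapur. Rigidity hierarchy in random point fields: random polynomials and determinantal processes. \emph{Comm. Math. Phys.} 388 (2021).
\bibitem{GL} S.~Ghosh and J.~L. Lebowitz. Number rigidity in superhomogeneous random point fields. \emph{J. Stat. Phys.} 166 (2017).
\bibitem{GP} S.~Ghosh and Y.~Peres. Rigidity and tolerance in point processes: Gaussian zeros and Ginibre eigenvalues. \emph{Duke Math. J.} 166 (2017).
\bibitem{HS} A.~E. Holroyd and T.~Soo. Insertion and deletion tolerance of point processes. \emph{Electron. J. Probab.} 18 (2013).
\bibitem{HKPV} J.~B. Hough, M.~Krishnapur, Y.~Peres and B.~Vir\'ag. \emph{Zeros of Gaussian Analytic Functions and Determinantal Point Processes}. AMS, 2009.
\bibitem{Ka} J.-P. Kahane. \emph{Some Random Series of Functions}, 2nd ed. Cambridge University Press, 1985.
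\bibitem{KL} M.~A. Klatt and G.~Last. On strongly rigid hyperfluctuating random measures. \emph{J. Appl. Probab.} 59 (2022).
\bibitem{KY} M.~Krishnapur and D.~Yogeshwaran. Stationary random measures: Covariance asymptotics, variance bounds and central limit theorems. arXiv:2411.08848.
\bibitem{LR24} R.~Lachi\`eze-Rey. Rigidity of random stationary measures and applications to point processes. Preprint, 2024.
\bibitem{LR25} R.~Lachi\`eze-Rey. Hyperuniform random measures, transport and rigidity. arXiv:2510.18392.
\bibitem{PS} Y.~Peres and A.~Sly. Rigidity and tolerance for perturbed lattices. arXiv:1409.4490.
\bibitem{ST} T.~Shirai and Y.~Takahashi. Random point fields associated with certain Fredholm determinants I. \emph{J. Funct. Anal.} 205 (2003).
\bibitem{So} A.~Soshnikov. Determinantal random point fields. \emph{Russian Math. Surveys} 55 (2000).
\bibitem{St} E.~M. Stein. \emph{Harmonic Analysis}. Princeton University Press, 1993.
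\bibitem{Th} E.~Thoma. Non-rigidity properties of the Coulomb gas. Preprint, 2023.
\bibitem{TSZ} S.~Torquato, A.~Scardicchio and C.~E. Zachary. Point processes in arbitrary dimension from fermionic gases, random matrix theory, and number theory. \emph{J. Stat. Mech.} (2008), P11019.
\end{thebibliography}

\end{document}
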